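\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,float}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A Doyen--Wilson theorem for Steiner systems of every strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Doyen and Wilson determined when a Steiner triple system of order $u$ is a subsystem of one of order $v$. We solve the same problem for Steiner systems $S(t,k,v)$, for all $k>t\geq 2$ and all large $v$. When $k=t+1$, the only condition on admissible orders $u<v$ is $v\geq 2u$. This settles the subdesign problem for Steiner quadruple systems in all but finitely many cases. When $k\geq t+2$, the standard counting bound is sufficient, except that one further divisibility condition is needed when it holds with equality.
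\end{abstract}

\begin{center}
{\small\textbf{Keywords:} Steiner system; subsystem; Steiner quadruple system; Doyen--Wilson theorem}
\end{center}

\section{Introduction}

Let $k>t\geq 2$ be integers. A \emph{Steiner system} $S(t,k,v)$ is a family of $k$-subsets, called \emph{blocks}, of a set of $v$ points such that any $t$ points lie in exactly one block. An integer $v\geq k$ is \emph{admissible} if $\binom{k-i}{t-i}$ divides $\binom{v-i}{t-i}$ for $0\leq i<t$. Admissibility is necessary for an $S(t,k,v)$ to exist, and Keevash \cite{K1} proved it sufficient for large $v$.

For $u<v$, an $S(t,k,v;u)$ is a family of blocks on $v$ points, with a distinguished set of $u$ points called the \emph{hole}, such that the $t$-subsets of the hole lie in no block and all other $t$-sets lie in exactly one. A given $S(t,k,u)$ is a subsystem of some $S(t,k,v)$ precisely when an $S(t,k,v;u)$ exists.

Counting the blocks through $t-2$ points of the hole and one point outside it shows that $v$ must be at least
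\[v^*=(k-t+1)(u-t+2)+t-1,\]
which we call the \emph{counting threshold} (see \cite{KR2}). Doyen and Wilson \cite{DW} proved that for triple systems this is the only condition on admissible $u$ and $v$. For quadruple systems, where $(t,k)=(3,4)$ and $v^*=2u$, the corresponding question is the long-standing \emph{subdesign problem} \cite{GH,HP}. Our first theorem answers it for large $v$, and applies whenever $k=t+1$.

\begin{theorem}\label{T:one}
Let $t\geq 2$ and $k=t+1$. There is an integer $v_0$ such that, for all admissible $u<v$ with $v>v_0$, an $S(t,k,v;u)$ exists if and only if $v\geq 2u$.
\end{theorem}

Necessity here is a case of a bound of Kreher and Rees \cite{KR1}. For larger blocks the answer involves an obstruction that does not arise when $t=2$.

\begin{theorem}\label{T:two}
Let $t\geq 2$ and $k\geq t+2$. There is an integer $v_0$ such that, for all admissible $u<v$ with $v>v_0$, an $S(t,k,v;u)$ exists if and only if
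\begin{itemize}[nosep]
\item[\textup{(i)}] $v>v^*$; or
\item[\textup{(ii)}] $v=v^*$ and $\gcd(u-t+2,(t-1)!)=1$.
\end{itemize}
\end{theorem}

Since $v_0$ does not depend on $u$, only finitely many pairs $(u,v)$ are left undecided for each $t$ and $k$.

Most earlier work concerns $t=2$. The case $k=4$ was completed by Rees and Stinson \cite{RS}, and for general $k$ Dukes, Lamken and Ling \cite{DLL} dealt with large orders satisfying $v>(k-1+\varepsilon)u$. For quadruple systems, Granville and Hartman \cite{GH} showed that $v\geq 12.54u$ suffices when $u$ is large. For general $t$, the minimum degree theorem of Glock, K\"uhn, Lo and Osthus \cite{GKLO} shows that $v\geq Cu$ suffices for large $v$, where $C=3\cdot 14^tk^{2t}/t!$. We know of no pair $(t,k)$ with $t\geq 3$ for which the exact condition had been found.

Our strategy is taken from the work of Chen, Horsley and Mammoliti \cite{CHM} on Zarankiewicz numbers. Near their threshold, counting forces edges of certain sizes to be scarce. Either a parity condition rules these edges out, or they can be placed first in such a way that a decomposition theorem for dense graphs supplies all the others. Near our threshold, the scarce blocks are those that meet the hole in certain numbers of points. The new difficulty is that there are usually at least of order $v^{t-1}$ of them, subject to conditions at every $(t-1)$-set, so we cannot write them down explicitly. We obtain them by balancing a solution in which blocks have signed weights, and then realising its degrees by genuine blocks. A decomposition theorem of Keevash \cite{K2,K3} completes the design.

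\section{Preliminaries and necessary conditions}\label{S:prelim}

An \emph{$r$-graph} is a family of $r$-sets. A \emph{weighting} is a real-valued function on sets, and it is \emph{integral} if its values are integers. We identify a family with its indicator function. For a weighting $\Phi$, put $\deg_\Phi(e)=\sum_{B\supseteq e}\Phi(B)$ and $|\Phi|=\deg_\Phi(\emptyset)$, and let $\partial_r\Phi$ be the restriction of $\deg_\Phi$ to $r$-sets. We sometimes write weightings as polynomials, with a set represented by the product of its points.

The ground set will be divided into \emph{parts}. The \emph{index} of a set is the vector of its intersection sizes with the parts, and a \emph{$\tau$-set} is a set of index $\tau$. For a weighting $\mu$, let $\bar\mu(e)$ be the average of $\mu$ over the sets with the same index as $e$. A weighting $\mu$ of $r$-sets is \emph{null} if $\sum_{x\in X\setminus f}\mu(f\cup\{x\})=0$ for each $(r-1)$-set $f$ and each part $X$. If $\Phi$ is supported on $\tau$-sets, then
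\begin{equation}\label{E:down}
\sum_{x\in X\setminus f}\deg_\Phi(f\cup\{x\})=(\tau_X-|f\cap X|)\deg_\Phi(f).
\end{equation}

From now on $u<v$ are admissible. Unless stated otherwise, the parts are the hole $U$ and its complement $W$. Let $G$ be the family of $t$-sets not contained in $U$, and put
\[w=v-u,\qquad m=k-t,\qquad c=\frac{v-v^*}{m+1}=\frac{w-1-m(u-t+2)}{m+1}.\]
The admissibility of $v$ makes $c$ an integer.

A $k$-set has \emph{type} $j$ if it has $j$ points in $U$. A \emph{solution} is a weighting $\Phi$ of the $k$-sets of types $0,\ldots,t-1$ with $\partial_t\Phi=G$. Thus an $S(t,k,v;u)$ is a nonnegative integral solution. For a solution $\Phi$, let $\Phi_j$ be its restriction to type $j$, and write $d_j=\deg_{\Phi_j}$ and $N_j=|\Phi_j|$.

Let $e$ have index $(a,b)$ with $a+b<t$. Counting the $t$-sets of index $(j,t-j)$ that contain $e$ gives
\begin{equation}\label{E:count}
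\sum_{i=j}^{t-1}\tbinom{i-a}{j-a}\tbinom{k-i-b}{t-j-b}d_i(e)=\tbinom{u-a}{j-a}\tbinom{w-b}{t-j-b}
\qquad\text{for }a\leq j\leq\min\{t-b,t-1\}.
\end{equation}
Say that $j$ is \emph{free} for $(a,b)$ if $t-b<j\leq\min\{t-1,k-b\}$. The system \eqref{E:count} is triangular, so the values $d_j(e)$ with $j$ free determine all the others. When $b\leq 1$ no type is free. In particular the numbers $N_j$, and hence the averages $\bar d_j$, are the same for every solution.

\begin{example}
Deleting a block from the Witt design $S(3,6,22)$ gives an $S(3,6,22;6)$, which has $v=v^*$. The orders $u=17$ and $v=50$ are admissible for $(t,k)=(3,5)$ and also satisfy $v=v^*$. However, \eqref{E:count} shows that an $S(3,5,50;17)$ would have no block of type $1$. The blocks through two points of $W$ would then split the $17$ points of $U$ into pairs, which is impossible.
\end{example}

Call a type $j$ \emph{rare} if $j=t-2$, or if $m=1$ and $j\equiv t\pmod 2$. The next lemma explains this name.

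\begin{lemma}\label{L:counts}
Every solution has the following properties.
\begin{itemize}[nosep]
\item[\textup{(i)}] $d_{t-2}(e)=c$ for each $e$ of index $(t-2,1)$, and so $N_{t-2}=\frac{cw}{m+2}\binom{u}{t-2}$.
\item[\textup{(ii)}] If $m=1$ and $w\geq k$, then
\[N_j=\frac{1}{v-t}\binom uj\binom{w}{k-j}\left(1-(-1)^{t-j}\binom{u-j}{t-j}\Big/\binom{w-1}{t-j}\right).\]
\item[\textup{(iii)}] If $v\to\infty$ and $u/w\to\xi\in(0,\frac1m]$, then $N_j/v^t$ has a positive limit, unless $\xi=\frac1m$ and $j$ is rare.
\end{itemize}
\end{lemma}

\begin{proof}
For $e$ of index $(t-2,1)$, the equations \eqref{E:count} are $d_{t-1}(e)=u-t+2$ and $(m+1)d_{t-2}(e)+md_{t-1}(e)=w-1$. This proves (i).

Now let $w\geq k$. Define $\phi_j$ by $N_j=\phi_j\binom uj\binom w{k-j}$, with $\phi_j=0$ for $j\geq t$. The weighting $\bar\Phi$ gives weight $\phi_j$ to each set of type $j$, and it is a solution. Hence
\[\sum_{l=0}^m\tbinom{u-t+s}{l}\tbinom{w-s}{m-l}\phi_{t-s+l}=1\qquad\text{for }1\leq s\leq t.\]
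When $m=1$, induction on $s$ gives (ii).

In the setting of (iii), induction on $s$ shows that $\phi_{t-s}w^m/m!$ has a limit $y_s$, and that $\sum_l\binom ml\xi^ly_{s-l}=1$, where $y_s=0$ for $s\leq 0$. So $y_s$ is the coefficient of $z^s$ in $z(1-z)^{-1}(1+\xi z)^{-m}$, that is,
\[y_s=\sum_{l=0}^{s-1}\tbinom{m+l-1}{l}(-\xi)^l.\]
The ratio of term $l+1$ to term $l$ has absolute value $\xi(m+l)/(l+1)$. This is at most $1$, with equality only if $\xi=\frac1m$ and $l(m-1)=0$. Pairing consecutive terms shows that $y_s>0$ unless $\xi=\frac1m$ and $t-s$ is rare.
\end{proof}

Let $j_0\in\{0,1\}$ have the same parity as $t$. When $m=1$ it is the smallest rare type.

\begin{lemma}\label{L:necessary}
For large $v$, the conditions in Theorems~\ref{T:one} and \ref{T:two} are necessary.
\end{lemma}

\begin{proof}
Suppose an $S(t,k,v;u)$ exists. Lemma~\ref{L:counts}(i) gives $c\geq 0$, so $v\geq v^*$ and $w$ is large. If $m=1$, then $N_{j_0}\geq 0$ and Lemma~\ref{L:counts}(ii) give $w-1\geq u-j_0$, so $v\geq 2u$.

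If $v=v^*$, there is no block of type $t-2$. The blocks through two fixed points of $W$ therefore induce a family of $(t-1)$-subsets of $U$ covering each $(t-2)$-subset once. For a prime $p\leq t-1$, the number of these through a given $(t-1-p)$-set is $\frac1p\binom{u-t+1+p}{p-1}$. This is not an integer if $p$ divides $u-t+2$.
\end{proof}

Our constructions begin with an integral solution that may have negative weights. We use the following classical result.

\begin{theorem}[\cite{GJ,Wil}]\label{T:GJW}
Let $q>r\geq 0$, and let the ground set have at least $2q$ points.
\begin{itemize}[nosep]
\item[\textup{(i)}] An integral weighting $\mu$ of $r$-sets equals $\partial_r\Phi$ for some integral weighting $\Phi$ of $q$-sets if and only if it is \emph{$q$-divisible}, meaning that $\binom{q-|e|}{r-|e|}$ divides $\deg_\mu(e)$ whenever $|e|\leq r$.
\item[\textup{(ii)}] Each integral weighting $\Phi$ of $q$-sets with $\partial_{q-1}\Phi=0$ is an integer combination of products $(x_1-y_1)\cdots(x_q-y_q)$ on $2q$ distinct points.
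\end{itemize}
\end{theorem}

An \emph{octahedron} of index $(a,b)$ is a product of $a$ differences of points of $U$ and $b$ differences of points of $W$, with all points distinct. The kernels described in (ii) for $U$ and for $W$ are direct summands of the respective groups of integral weightings. So the integral null weightings supported on index $(a,b)$ form their tensor product, and are therefore integer combinations of octahedra. Likewise, real null weightings are real combinations of octahedra.

\begin{lemma}\label{L:integral}
If $u,w\geq 2k$, there is an integral solution. If also $m\geq 2$ and Theorem~\ref{T:two}\textup{(ii)} holds, there is one with $\Phi_{t-2}=0$.
\end{lemma}

\begin{proof}
We define $\Phi_{t-1},\ldots,\Phi_0$ in turn. Suppose that $G'=G-\sum_{i>j}\partial_t\Phi_i$ vanishes on all sets with more than $j$ points in $U$. It is $k$-divisible because $u$ and $v$ are admissible. So, for each $j$-set $A\subseteq U$, the weighting $f\mapsto G'(A\cup f)$ of the $(t-j)$-subsets of $W$ is $(k-j)$-divisible. By Theorem~\ref{T:GJW} it equals $\partial_{t-j}\Psi_A$ for an integral weighting $\Psi_A$ of the $(k-j)$-subsets of $W$. Take $\Phi_j=\sum_AA\cdot\Psi_A$. Then $G'-\partial_t\Phi_j$ vanishes on all sets with at least $j$ points in $U$, and we can continue.

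For the second claim, let $K$ be the family of all $(t-1)$-subsets of $U$. Then $\partial_{t-2}K$ is $(t-1)$-divisible and has the constant value $u-t+2$, which is coprime to $(t-1)!$. So there is an integral weighting $K'$ of these subsets with $\partial_{t-2}K'=1$ on $U$. Let $P$ be a partition of $W$ into $(m+1)$-sets, which exists by admissibility. As $c=0$, the weighting $1-(u-t+2)\partial_2P$ of the pairs in $W$ has degree $0$ at each point. Hence it equals $\partial_2P'$ for an integral weighting $P'$ of $(m+1)$-sets, and $\partial_1P'=0$.

Now $\Phi_{t-1}=K\cdot P+K'\cdot P'$ has degree $1$ on every set of index $(t-1,1)$ or $(t-2,2)$. We may therefore take $\Phi_{t-2}=0$ and proceed as before.
\end{proof}

\section{Values of $v$ far from the counting threshold}\label{S:far}

If sufficiency failed in Theorem~\ref{T:one} or \ref{T:two}, there would be a sequence of counterexamples $(u,v)$ with $v\to\infty$. On a subsequence, $u/w$ tends to some $\xi\in[0,\frac1m]$, and $c$ is either constant or tends to infinity. We fix a sequence of pairs with these properties that satisfy the conditions of the relevant theorem, and show that its late terms have designs. The cases are listed in Table~\ref{Tab:cases}.

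\begin{table}[H]
\centering
\begin{tabular}{ll|c}
\multicolumn{2}{c|}{case} & result\\ \hline\hline
$\xi<1/m$ & & Lemma~\ref{L:far}\\ \hline
$\xi=1/m$ & $c\to\infty$ & Lemma~\ref{L:easy}\\
$\xi=1/m$ & $c=0$ and $m\geq 2$ & Lemma~\ref{L:easy}\\
$\xi=1/m$ & $c$ constant, with $c\geq 1$ or $m=1$ & Lemma~\ref{L:constant}
\end{tabular}
\caption{Cases in the proof of sufficiency}\label{Tab:cases}
\end{table}

All objects below depend on $v$, and conclusions are asserted for large $v$. Indices and uniformities are fixed. Estimates are uniform over the sets involved, $\Theta$ and $\Omega$ denote positive quantities, and each part has size $\Theta(v)$.

\subsection*{Decompositions with several kinds of block}

A nonnegative weighting of $r$-sets is \emph{sparse} if every $(r-1)$-set has degree $o(v)$. A bounded nonnegative integral weighting $\mu$ of $r$-sets is \emph{typical} if its average on each index is either $0$ or $\Omega(1)$ and, for each fixed $h$, all distinct $(r-1)$-sets $f_1,\ldots,f_h$ and each part $X$,
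\[\sum_x\prod_{l=1}^h\mu(f_l\cup\{x\})=\sum_x\prod_{l=1}^h\bar\mu(f_l\cup\{x\})+o(v).\]
Here $x$ runs over $X\setminus\bigcup_lf_l$.

Two ways of obtaining typical weightings will be used repeatedly. First, typicality survives adding or subtracting bounded sparse integral weightings on the indices already present, provided the result is nonnegative. Second, suppose that $\mu$ is typical and the values $\nu(e)$ are independent bounded nonnegative random integers with means $p_e\mu(e)$, where $p_e$ depends only on the index of $e$ and is $0$ or $\Theta(1)$. Then $\nu$ is typical with high probability, by Hoeffding's inequality.

For an $r$-graph $J$ and a set $e$, let $J(e)$ be the vector that records, for each index, the number of edges of that index containing $e$.

\begin{theorem}[{\cite[Theorem 3.2]{K3}, a case of \cite[Theorem 7.8]{K2}}]\label{T:Keevash}
Let $H$ be a fixed $r$-graph whose vertices are divided into parts corresponding to those of the ground set. Let $J$ be a typical $r$-graph whose edges have the same set of indices as those of $H$. Suppose that, for each set $e$, the vector $J(e)$ is an integer combination of vectors $H(f)$ in which $f$ has the same index as $e$. Then $J$ can be partitioned into copies of $H$ that respect the parts.
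\end{theorem}

In \cite{K3} the ratios of the part sizes are bounded by a growing function of $|V(H)|$. Adding isolated vertices to $H$ removes this restriction.

We also need a theorem of Ehard, Glock and Joos \cite{EGJ}. The form below follows from the weighted version in \cite[Corollary 3.6]{JKS} on discarding edges of negligible weight.

\begin{theorem}[\cite{EGJ,JKS}]\label{T:nibble}
Consider a hypergraph of fixed uniformity with $v^{O(1)}$ edges and nonnegative edge weights $\omega$, such that the total weight is at most $1$ at each vertex and $O(1/v)$ at each pair of vertices. Given $v^{O(1)}$ sets $E$ of edges, each with $\omega(E)\geq\sqrt v$, there is a matching that has $(1+o(1))\omega(E)$ edges in each $E$.
\end{theorem}

For an $(r+1)$-graph $Z$, call a family $F$ \emph{$Z$-separated} if $Z+\partial_{r+1}F\leq 1$. That is, no member of $F$ contains an edge of $Z$, and no two members share $r+1$ points.

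\begin{lemma}\label{L:approx}
Let $\tau$ be an index of size $q>r\geq 1$, let $\nu$ be a bounded nonnegative integral weighting of $r$-sets, and let $Z$ be a sparse $(r+1)$-graph. Suppose that
\begin{itemize}[nosep]
\item[$(*)$] $\partial_r\omega=(1+o(1))\nu$ for some nonnegative weighting $\omega$ of $\tau$-sets with values $O(v^{r-q})$.
\end{itemize}
Then there is a $Z$-separated family $F$ of $\tau$-sets such that $\nu-\partial_rF$ is nonnegative and sparse. Moreover, $(*)$ holds if $\nu$ is typical and $\bar\nu=(1+o(1))\partial_r\omega_0$, where $\omega_0$ gives all $\tau$-sets the same weight $\Theta(v^{r-q})$.
\end{lemma}

\begin{proof}
Only $o(v^{q-r})$ of the $\tau$-sets through a given $r$-set contain an edge of $Z$. After setting the weights of all such sets to zero and scaling by $1-o(1)$, we still have $(*)$, and also $\partial_r\omega\leq\nu$.

Form a hypergraph whose vertices are $\nu(e)$ copies of each $r$-set $e$, together with all $(r+1)$-sets. A $\tau$-set $B$ of positive weight gives one edge for each way of choosing a copy of every $r$-subset of $B$. This edge consists of the chosen copies and the $(r+1)$-subsets of $B$. Divide $\omega(B)$ equally among these edges. The total weight is then at most $1$ at each vertex and $O(1/v)$ at each pair.

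Apply Theorem~\ref{T:nibble}, tracking the edges that arise from sets $B\supseteq f$, for each $(r-1)$-set $f$ with $\deg_\omega(f)\geq\sqrt v$. The matching gives a $Z$-separated family $F$ with $\partial_rF\leq\nu$ and $\deg_F(f)\geq\deg_\omega(f)-o(v)$ for every $f$. Hence $\nu-\partial_rF$ is sparse.

For the last claim take $\omega(B)=\omega_0(B)\prod_e\nu(e)/\bar\nu(e)$, where $e$ runs over the $r$-subsets of $B$. To sum this over the $\tau$-sets through an $r$-set, add their points one at a time and use typicality at each step. This gives $(*)$.
\end{proof}

The next lemma combines several kinds of block by taking their disjoint union, a device also used in \cite{GKLO}.

\begin{lemma}\label{L:dense}
Let $J$ be a typical $r$-graph, where $r\geq 2$, and let $\mathcal T$ be a set of indices of size at least $r$. For each $\tau\in\mathcal T$, let $\Psi_\tau$ be an integral weighting of $\tau$-sets with $|\Psi_\tau|=\Theta(v^r)$. If $J-\sum_\tau\partial_r\Psi_\tau$ is null, then $J=\partial_rF$ for a family $F$ of sets with indices in $\mathcal T$.
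\end{lemma}

\begin{proof}
Let $h_\tau(\iota)$ be the number of $r$-subsets of index $\iota$ in a $\tau$-set. Then $J$ has $E_\iota=\sum_\tau|\Psi_\tau|h_\tau(\iota)$ edges of index $\iota$. Put $N=\frac12\min_\tau|\Psi_\tau|$. Independently, place each edge of index $\iota$ in $J_\tau$ with probability $(|\Psi_\tau|-N)h_\tau(\iota)/E_\iota$, for each $\tau$, and in $J_0$ with the remaining probability. With high probability all these graphs are typical and have asymptotically their expected densities.

By Lemma~\ref{L:approx} there are families $F_\tau$ of $\tau$-sets with $J_\tau-\partial_rF_\tau$ nonnegative and sparse. (If $\tau$ has size $r$, take $F_\tau=J_\tau$.) Thus $|\Psi_\tau|-|F_\tau|=N+o(v^r)$. Delete $o(v^r)$ members of each $F_\tau$, chosen uniformly at random, to make these differences all equal. With high probability the deleted sets cover a sparse $r$-graph, so $J'=J-\sum_\tau\partial_rF_\tau$ is typical, as $J_0$ is.

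Let $H$ be the disjoint union of one complete $r$-graph on a $\tau$-set for each $\tau\in\mathcal T$. Then $J'(\emptyset)$ is an integer multiple of $H(\emptyset)$. For $0<|e|<r$, nullity gives
\[J'(e)=\sum_\tau\deg_{\Psi_\tau-F_\tau}(e)\,H(f_\tau),\]
where $f_\tau$ is a set with the index of $e$ in the component for $\tau$, and we omit those $\tau$ for which there is no such set. The condition for $|e|\geq r$ is trivial. So Theorem~\ref{T:Keevash} decomposes $J'$.
\end{proof}

\subsection*{Constructing the designs}

\begin{lemma}\label{L:far}
If $\xi<\frac1m$, then an $S(t,k,v;u)$ exists.
\end{lemma}

\begin{proof}
If $\xi=0$, regard the ground set as a single part. Then $G$ is $k$-divisible and has sparse complement, so Theorem~\ref{T:Keevash} applies with $H$ the complete $t$-graph on $k$ points.

If $\xi>0$, use the parts $U$ and $W$. Now $G$ is typical because it is constant on each index. Lemma~\ref{L:integral} gives an integral solution, and every $N_j$ is $\Theta(v^t)$ by Lemma~\ref{L:counts}(iii). Apply Lemma~\ref{L:dense}.
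\end{proof}

\section{Values of $v$ near the counting threshold}\label{S:near}

Throughout this section $\xi=\frac1m$, so $c=o(v)$. If $m=1$, then admissibility makes $w$ even and $u\equiv t+1\pmod 2$, so the hypothesis $v\geq 2u$ gives $w\geq u+1-j_0$. We call the case where $m=1$ and $w=u+1-j_0$ \emph{tight}. Parts (i) and (ii) of Lemma~\ref{L:counts} give the following for each rare type $j$.
\begin{itemize}[nosep]
\item If $c\to\infty$, then $N_j=\Theta(cv^{t-1})$.
\item If $c$ is constant, with $c\geq 1$ or $m=1$, then $N_j=\Theta(v^{t-1})$. The one exception is that $N_{j_0}=0$ in the tight case.
\end{itemize}

\subsection*{Realising prescribed degrees}

We use two further standard results. The first follows from its usual form, for matrices with entries $0$ and $1$, by splitting each row according to the values of its entries.

\begin{theorem}[\cite{BF}]\label{T:BF}
For each $D$ there is a $D'$ with the following property. If $A$ is an integer matrix whose columns have $\ell_1$-norm at most $D$, then each coordinate of any real vector $z$ can be rounded to its floor or ceiling so that no coordinate of $Az$ changes by more than $D'$.
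\end{theorem}

\begin{theorem}[\cite{Hax}]\label{T:Haxell}
If the vertices of a graph of maximum degree at most $\Delta$, where $\Delta\geq 1$, are partitioned into classes of size at least $2\Delta$, then some independent set meets every class.
\end{theorem}

The following lemma will produce the rare blocks. Its third step adapts the way in which Keevash encodes large sets of designs \cite{K2}.

\begin{lemma}\label{L:realise}
Let $\tau$ be an index of size $q>r\geq 1$, let $\Phi$ be an integral weighting of $\tau$-sets, let $\mu=\partial_r\Phi$, and let $Z$ be a sparse $(r+1)$-graph. Suppose that either
\begin{itemize}[nosep]
\item[\textup{(a)}] $|\Phi|=\Theta(v^r)$ and $\mu$ is typical; or
\item[\textup{(b)}] $|\Phi|/v^r\to\infty$, $|\Phi|=o(v^{r+1})$ and $\mu=(1+o(1))\bar\mu$.
\end{itemize}
Then $\mu=\partial_rF$ for some $Z$-separated family $F$ of $\tau$-sets.
\end{lemma}

\begin{proof}
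We first reduce (b) to the following hypothesis.
\begin{itemize}
\item[(b$'$)] $|\Phi|=\Theta(v^r)$, every $r$-subset $e$ of a $\tau$-set has $|\mu(e)-\bar\mu(e)|+1\leq 2^{-q-1}\bar\mu(e)$, and $\partial_{r-1}\Phi$ is everywhere within $o(v)$ of its average on the same index.
\end{itemize}
Suppose (b) holds. Let $C$ be a large constant and $p=\lfloor|\Phi|/(Cv^r)\rfloor$. For $0\leq i\leq p$, use Theorem~\ref{T:BF} to round $\frac ip\Phi$ to an integral weighting $\Phi^{(i)}$, changing every degree by at most a constant $D'$ that depends only on $q$. Then $\Phi^{(0)}=0$ and $\Phi^{(p)}=\Phi$. All degrees of $\Phi^{(i)}-\Phi^{(i-1)}$ are within $2D'$ of those of $\frac1p\Phi$. So these differences satisfy (b$'$), uniformly in $i$, once $C$ is large enough.

Realise the differences one after another, each time adding the $(r+1)$-sets just covered to $Z$. In total this increases the degree of an $r$-set $e$ in $Z$ by at most $(q-r)\mu(e)=o(v)$, so $Z$ stays sparse uniformly in $i$. We may therefore assume (a) or (b$'$). In both cases $\mu$ is bounded.\smallskip

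\noindent\textbf{Step 1: an approximate decomposition.}
Fix $\theta\in(0,\frac12]$ with $\theta\mu\leq 1$. Form an $r$-graph $R$ by including each $e$ independently, with probability $\theta\mu(e)$ in case (a) and $\theta\bar\mu(e)$ in case (b$'$). Then $R\leq\mu$, and $R$ is typical with high probability. Put $\nu=\mu-R$ and $\omega_0=(1-\theta)\bar\Phi$.

We check that $\nu$ satisfies $(*)$ with high probability. In case (a), $\nu$ is typical and the last part of Lemma~\ref{L:approx} applies. In case (b$'$), write $\nu(e)=(1+\delta(e))(1-\theta)\bar\mu(e)$, so that $|\delta(e)|\leq 2^{-q}$. By \eqref{E:down} and Hoeffding's inequality, the average of $\delta(e)$ as one point of $e$ varies within its part is $o(1)$. Hence $\omega(B)=\omega_0(B)(1+\sum_e\delta(e))$, with the sum over the $r$-subsets of $B$, satisfies $(*)$.

Lemma~\ref{L:approx} now gives a $Z$-separated family $F_1$ such that $L=\nu-\partial_rF_1$ is nonnegative and sparse. The graph $Z_1=Z+\partial_{r+1}F_1$ is also sparse.\smallskip

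\noindent\textbf{Step 2: covering $L$.}
View $L$ as a multiset. Choose $\varepsilon=o(1)$ such that each $(r-1)$-set has degree at most $\varepsilon v$ in $L$, with $\varepsilon\geq 1/v$, and put $\ell=\lceil\sqrt\varepsilon\,v\rceil$. A \emph{candidate} for a member $e$ of $L$ is a $\tau$-set $B\supset e$ with a label from $\{1,\ldots,\ell\}$, such that $B$ contains no edge of $Z_1$ and its $r$-subsets other than $e$ lie in $R$. By typicality, each member has $\Omega(\ell v^{q-r})$ candidates.

Candidates for different members $e$ and $e'$ \emph{conflict} if they share an $r$-set other than $e$ and $e'$, or share $r+1$ points, or share $r-1$ points and have the same label.

Fix a set $g$ with $|g|\leq r+1$. For $i<r$ there are $O(\varepsilon v^{r-i})$ members $e'$ of $L$ with $|e'\cap g|=i$. So there are $O(\varepsilon v^{q-|g|})$ pairs $(e',B')$ with $e'\not\subseteq g$ and $B'\supseteq e'\cup g$. If $|g|=r+1$, there are also $O(v^{q-r-1})$ such pairs with $e'\subseteq g$. It follows that each candidate conflicts with $o(\ell v^{q-r})$ others.

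Theorem~\ref{T:Haxell} gives one candidate for each member of $L$, with no conflicts. These form a $Z_1$-separated family $F_2$. Because of the labels, each $(r-1)$-set lies in at most $\ell=o(v)$ of them. Hence
\[R'=R+L-\partial_rF_2=\partial_r\Phi',\qquad\text{where }\Phi'=\Phi-F_1-F_2,\]
is a typical $r$-graph, and $|\Phi'|=\Theta(v^r)$. The graph $Z_2=Z_1+\partial_{r+1}F_2$ is sparse.\smallskip

\noindent\textbf{Step 3: decomposing $R'$ while avoiding $Z_2$.}
Add a third part $Y$ of size $\lfloor\eta v\rfloor$, where $\eta>0$ is a small constant, and fix $y_0\in Y$. Let $(R_{y_0},\Phi_{y_0})=(R',\Phi')$. For each other $y\in Y$, independently, let $(R_y,\Phi_y)$ be the image of $(R',\Phi')$ under uniformly random permutations of $U$ and $W$. Let $J$ consist of the $(r+1)$-subsets of $U\cup W$ that are not in $Z_2$, together with the sets $e\cup\{y\}$ for $y\in Y$ and $e\in R_y$.

We claim that $J$ is typical with high probability. Consider first extensions into $Y$. By the typicality of $R'$, the probability that boundedly many distinct $r$-subsets of $U\cup W$ all lie in $R_y$, for $y\neq y_0$, is the product of their densities plus $o(1)$. These events are independent for different $y$. Next consider extensions into $U$ or $W$. An $r$-subset of $U\cup W$ has only $o(v)$ non-neighbours there. Group the sets of the form $f\cup\{y\}$ according to $y$. The common neighbourhood of each group has the required size, again by the typicality of $R'$. Once we condition on the preimages of the points involved, these neighbourhoods for $y\neq y_0$ are, apart from boundedly many points, independent uniformly random sets of given sizes. Hoeffding's inequalities now prove the claim.

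The weighting $\Psi=\sum_y\Phi_y\cdot y$ is supported on index $(\tau,1)$ and has total $\Theta(v^{r+1})$. The difference $J-\partial_{r+1}\Psi$ is integral and vanishes on sets meeting $Y$. For small $\eta$, its total on each index $(a,r+1-a,0)$ is $\Theta(v^{r+1})$. Regard this difference as a weighting of blocks of size $r+1$. Then Lemma~\ref{L:dense} decomposes $J$ into $(\tau,1)$-sets and single edges that miss $Y$.

Deleting $y_0$ from the sets that contain it gives a $Z_2$-separated family $F_3$ with $\partial_rF_3=R'$. Take $F=F_1+F_2+F_3$.
\end{proof}

\subsection*{Balancing an integral solution}

Let $a+b<t$, let $j$ be free for $(a,b)$, and let $Q$ be an octahedron of index $(a,b)$. A \emph{$j$-move on $Q$} is a weighting
\[M=Q\cdot S\cdot\prod_{l=1}^{t+1-a-b}(x_l-y_l),\]
where $x_l\in U$, $y_l\in W$, the set $S$ has $m-1$ points of which $j-(t+1-b)$ are in $U$, and all the points are distinct. Such an $S$ exists because $j$ is free.

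Since $M$ has $t+1$ factors that are differences, $\partial_tM=0$. Its sets have types between $a$ and $j$. So adding a multiple of $M$ to a solution gives a solution. The part of $M$ of each type has $Q$ as a factor. Hence adding $M$ can change $d_i(e)$ only if $e$ has at least $a$ points in $U$ and at least $b$ points in $W$. If $e$ has index exactly $(a,b)$, the change is
\begin{equation}\label{E:move}
(-1)^{j-i}\tbinom{t+1-a-b}{j-i}Q(e).
\end{equation}

\begin{lemma}\label{L:balance}
There is an integral solution with $d_j(e)=\bar d_j(e)+O(1)$ for all $j$ and all $e$ with $|e|<t$. In the tight case we may also require $d_j(e)=\bar d_j(e)$ for those $e$ with $|e\cap U|\leq j_0$, and then $\partial_{t-1}\Phi_{j_0}=0$.
\end{lemma}

\begin{proof}
Start with an integral solution from Lemma~\ref{L:integral}. We treat the indices $(a,b)$ with $a+b<t$ in lexicographic order, adding real multiples of moves to make every $d_j$ equal to $\bar d_j$ on the current index. These moves do not affect earlier indices.

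At index $(a,b)$, take the free types $j$ in decreasing order. The restriction of $d_j-\bar d_j$ to this index is null, by \eqref{E:down} and our treatment of $(a-1,b)$ and $(a,b-1)$. Write it as a combination of octahedra, with integer coefficients if it is integral, and subtract the corresponding combination of $j$-moves. By \eqref{E:move}, this makes $d_j=\bar d_j$ on the index without disturbing larger types. When all free types have been treated, \eqref{E:count} gives $d_j=\bar d_j$ for the other types as well.

At the end, round the coefficients of all the moves using Theorem~\ref{T:BF}. Each move changes boundedly many of the numbers $d_j(e)$, each by a bounded integer. So we obtain an integral solution with $d_j(e)=\bar d_j(e)+O(1)$.

Now suppose we are in the tight case. We show by induction that the coefficients used at indices with $a\leq j_0$ are integers. We may assume $b\geq 2$, and then the only free type is $k-b$. By \eqref{E:move}, each move used at $(a,b)$ changes $d_a$ and $d_{k-b}$ by the same amount, up to a fixed sign. Hence, just before this index is treated,
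\[d_{k-b}-\bar d_{k-b}=\pm(d_a-\bar d_a).\]
The solution is still integral at that point, so it is enough that $\bar d_a$ be an integer. If $a=j_0$, then $\bar d_a=0$. Otherwise $a=0$, $j_0=1$ and $w=u$. Averaging \eqref{E:count} with $j=0$ then gives $(t+1-b)\bar d_0=\binom{u-b}{t-b}$, and $\bar d_0$ is an integer because $u$ is admissible.

So the rounding affects only moves with $a>j_0$, and these do not change the degrees of sets with at most $j_0$ points in $U$. The last assertion follows because $N_{j_0}=0$.
\end{proof}

\subsection*{Placing the rare blocks}

\begin{lemma}\label{L:complete}
Let $\Phi$ be an integral solution. Suppose that, for each rare $j$, either $\partial_{t-1}\Phi_j=0$ or $\Phi_j$ satisfies \textup{(a)} or \textup{(b)} of Lemma~\ref{L:realise} with $r=t-1$. Then an $S(t,k,v;u)$ exists.
\end{lemma}

\begin{proof}
For each rare $j$ in turn, we find a family $F_j$ of blocks of type $j$ with $\partial_{t-1}F_j=\partial_{t-1}\Phi_j$. If the right side is zero, take $F_j$ empty. Otherwise apply Lemma~\ref{L:realise}, with $Z$ the sparse family of $t$-sets covered so far.

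No $t$-set is covered twice, and the covered sets form a sparse subgraph of $G$. So $J=G-\sum_j\partial_tF_j$ is a typical $t$-graph. Moreover,
\[J-\sum_{j\text{ not rare}}\partial_t\Phi_j=\sum_{j\text{ rare}}\partial_t(\Phi_j-F_j),\]
which is null by \eqref{E:down}. Each type that is not rare has $N_j=\Theta(v^t)$ by Lemma~\ref{L:counts}(iii). Hence Lemma~\ref{L:dense} decomposes $J$ into blocks.
\end{proof}

\begin{lemma}\label{L:easy}
If $c\to\infty$, or if $c=0$ and $m\geq 2$, then an $S(t,k,v;u)$ exists.
\end{lemma}

\begin{proof}
If $c\to\infty$, take the solution from Lemma~\ref{L:balance}. For rare $j$, the nonzero averages of $\partial_{t-1}\Phi_j$ are $\Theta(c)$ and the deviations from them are bounded, so $\Phi_j$ satisfies (b). If $c=0$ and $m\geq 2$, then condition (ii) of Theorem~\ref{T:two} holds by assumption, and Lemma~\ref{L:integral} gives an integral solution with $\Phi_{t-2}=0$. In each case Lemma~\ref{L:complete} applies.
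\end{proof}

When $c$ is constant, the errors in Lemma~\ref{L:balance} may exceed the averages, so some degrees may be negative. One more adjustment corrects this.

\begin{lemma}\label{L:constant}
If $c$ is constant, with $c\geq 1$ or $m=1$, then an $S(t,k,v;u)$ exists.
\end{lemma}

\begin{proof}
Take the solution from Lemma~\ref{L:balance} and consider the indices $(a,b)$ with $a+b=t-1$. The degrees of all rare types are already constant on $(a,b)$, and hence nonnegative, in each of these situations:
\begin{itemize}[nosep]
\item $b\leq 1$;
\item $m\geq 2$ and $b>m+2$;
\item we are in the tight case and $a\leq j_0$.
\end{itemize}
We leave such indices alone. On each remaining index, define a weighting $\psi$ and a free type $j^*$ by the following table, where $\sigma\in\{0,1\}$ has the same parity as $u-t+3$.

\begin{center}
\begin{tabular}{ll||c|c|c}
\multicolumn{2}{c||}{case} & rare types present & $\psi$ & $j^*$\\ \hline
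$m\geq 2$ & $b=2$ & $t-2$ & $\frac12(d_{t-2}-\sigma)$ & $t-1$\\
$m\geq 2$ & $3\leq b\leq m+2$ & $t-2$ & $d_{t-2}$ & $t-2$\\
$m=1$ & $b$ even & $a+1$ & $\frac12d_{a+1}$ & $a+2$\\
$m=1$ & $b$ odd & $a,\ a+2$ & $\min\{d_a,d_{a+2}\}$ & $a+2$
\end{tabular}
\end{center}

In rows 1, 3 and 4, equation \eqref{E:count} gives $d_{a+1}+2d_{a+2}=u-a$. In row 3 the number $u-a=u-t+1+b$ is even. So $\psi$ is always integral. In row 4 we also have $2d_a+d_{a+1}=w-b$, so $d_{a+2}-d_a$ is constant on the index.

Thus each listed rare degree equals $\alpha\psi+\beta$ on the index, where $\alpha\in\{1,2\}$ and $\beta$ is a bounded nonnegative integer, and these relations hold in every solution. By \eqref{E:move}, a $j^*$-move on $Q$ changes $\psi$ by $\pm Q$.

The average $\rho$ of $\psi$ is $\Theta(1)$. In rows 2--4 this holds because each listed type has $N_j=\Theta(v^{t-1})$. In row 1 it holds because Lemma~\ref{L:counts}(i) gives
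\[\bar d_{t-2}=\frac{c(m+1)(u-t+3)}{w-1}\longrightarrow\frac{c(m+1)}{m}>1\geq\sigma.\]

Independently for each set $e$ of index $(a,b)$, let $g(e)$ be the floor or ceiling of $\rho-v^{-1/3}$, chosen to have mean $\rho-v^{-1/3}$. By \eqref{E:down} and Lemma~\ref{L:balance}, the degrees of $(t-2)$-sets in $\psi$ are within $O(1)$ of their averages. With high probability, their degrees in $g$ are within $v^{0.6}$ of their expectations. The nonzero averages of $\partial_{t-2}(\psi-g)$ are then $\Theta(v^{2/3})$, and $\psi-g$ satisfies Lemma~\ref{L:realise}(b) with $q=t-1$ and $r=t-2$. Note that $r\geq 1$, since $b\geq 2$.

We obtain a family $F$ of sets of index $(a,b)$ with $\partial_{t-2}F=\partial_{t-2}(\psi-g)$. So $F$ is sparse and $g+F-\psi$ is null. Write the latter as an integer combination of octahedra, and add the corresponding $j^*$-moves with the appropriate sign. This gives an integral solution in which $\psi$ has become $g+F$. The degrees of smaller sets, and of $(t-1)$-sets of other indices, are unchanged. In the tight case no set of type $j_0$ is involved, because $a>j_0$.

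Do this for every index covered by the table, with independent random choices. Let $j$ be rare with $N_j>0$. Then $\partial_{t-1}\Phi_j$ is the sum of two nonnegative integral weightings. The first has independent bounded values, whose means depend only on the index and are $\bar d_j+o(1)$; it vanishes where $\bar d_j$ does. The second is bounded and sparse. So $\partial_{t-1}\Phi_j$ is typical with high probability, and $\Phi_j$ satisfies (a). In the tight case we still have $\partial_{t-1}\Phi_{j_0}=0$. Lemma~\ref{L:complete} now gives the design.
\end{proof}

\subsection*{Proofs of Theorems~\ref{T:one} and \ref{T:two}}

\begin{proof}[Proof of Theorems~\ref{T:one} and \ref{T:two}]
Necessity is Lemma~\ref{L:necessary}. Suppose that infinitely many pairs $(u,v)$ satisfy the stated conditions but have no $S(t,k,v;u)$. Then some infinite sequence of them lies in a single row of Table~\ref{Tab:cases}. The lemma named in that row gives designs for all late terms of the sequence, a contradiction.
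\end{proof}

\section{Conclusion}

For large admissible orders, the obstructions to embedding one Steiner system in another are the counting bounds and, when $k\geq t+2$ and $v=v^*$, the divisibility conditions for the system $S(t-2,t-1,u)$ that each pair of outside points induces on the hole. Our argument gives no usable value of $v_0$, so the finitely many remaining cases of the subdesign problem for quadruple systems will need other methods. It would also be natural to treat designs in which each $t$-set is covered $\lambda>1$ times, or designs with several holes. With several holes the block counts need not be determined by the parameters, and the first task would be to describe the region in which a nonnegative real solution exists.

\end{document}
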